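\documentclass{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bg}{\mathbf{g}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Area}{Area}

\title[Critical surfaces of every genus]{Critical points of renormalized area \\ of every genus in hyperbolic four-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\subjclass[2020]{Primary 53A10; Secondary 53C42, 53C43, 58E12.}
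\keywords{Minimal surfaces, hyperbolic space, renormalized area, higher codimension, free boundary, gluing}
\maketitle

\begin{abstract}
For every $g\geq 1$ we construct infinitely many properly embedded, orientable minimal surfaces in $\HH^4$ of genus $g$, with connected boundary, that are critical for renormalized area. The construction uses a duality with free boundary minimal surfaces in a round hemisphere, under which renormalized area becomes minus the area.
\end{abstract}

\section{Introduction}

This article concerns the topology of minimal surfaces in hyperbolic space that are critical for the renormalized area. We use the model
\[
\HH^{n+1}=\{(x,r)\in\R^n\times\R : r>0\},\qquad g_H=r^{-2}(|dx|^2+dr^2).
\]
Let $Y\subset\HH^{n+1}$ be a minimal surface which is the interior of a compact connected surface $\bar Y$, smoothly and properly embedded in the closed half-space, with boundary $\gamma\subset\{r=0\}$. As $\epsilon\to0$,
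\[
\Area(Y\cap\{r>\epsilon\})=c\,\epsilon^{-1}+\mathcal A(Y)+o(1),
\]
and $\mathcal A(Y)$ is the renormalized area of Graham-Witten \cite{GW}. Alexakis-Mazzeo \cite[Proposition 3.1]{AM} expressed it in terms of the second fundamental form $A$:
\begin{equation}\label{AMf}
\mathcal A(Y)=-2\pi\chi(Y)-\frac12\int_Y|A|^2\,dA .
\end{equation}
Bernstein \cite{Be} proved that totally geodesic disks are its only maximizers.

If $s$ is arclength on $\gamma$, then near the boundary $Y$ is a normal graph
\begin{equation}\label{graph}
x=\gamma(s)+\tfrac12\gamma''(s)r^2+U_3(s)r^3+O(r^4).
\end{equation}
For any variation through surfaces that meet $\{r=0\}$ orthogonally,
\[
\frac{d}{dt}\Big|_{t=0}\mathcal A(Y_t)=-3\int_\gamma\langle U_3,\dot\gamma\rangle\,ds ;
\]
see \cite{AM}, \cite{MK} and \cite[Proposition 2.3]{GNT}. We therefore call $Y$ \emph{critical} if $U_3=0$. This is the stronger of the two notions of criticality in \cite{GNT}, and it implies criticality among minimal surfaces.

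In $\HH^3$, a critical surface with connected boundary is a totally geodesic disk \cite[Theorem 7.1]{AM}. Gursky-Nguyen-Tyrrell \cite{GNT} recently reached the same conclusion in every codimension, assuming that $|A|^2<2$ or that $\int_Y|A|^2$ is sufficiently small. Their work leaves open what happens without a smallness hypothesis. We show that rigidity then fails in every positive genus, already in codimension two.

\begin{theorem}\label{Thm1}
Let $\Sigma$ be a compact, connected, orientable surface of genus $g$ with $b\geq1$ boundary components and $\chi(\Sigma)<0$. Assume one of the following: \smallskip

\noindent $(i)$ $b=1$ or $b=2$; \smallskip

\noindent $(ii)$ $g=0$; \smallskip

\noindent $(iii)$ $b=\gcd(p,q)$ and $\chi(\Sigma)=p+q-pq$ for some integers $p,q\geq2$. \smallskip

\noindent Then for every sufficiently large integer $N$ there is a properly embedded critical minimal surface $Y_N\subset\HH^4$, smooth up to the boundary, with $\bar Y_N$ diffeomorphic to $\Sigma$. Moreover,
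\begin{equation}\label{areaN}
\mathcal A(Y_N)=-2\pi\big(\chi(\Sigma)+kN\big)+o(1),\qquad N\to\infty,
\end{equation}
where $k$ is a positive integer independent of $N$.
\end{theorem}

The surfaces $\bar Y_N$ reflect smoothly across the ideal boundary. This gives embedded four-dimensional counterparts of the Willmore tori of Babich-Bobenko \cite{BB}, which is the second part of the next statement.

\begin{corollary}\label{Cor}
$(i)$ For every $n\geq3$ and $g\geq1$, the space $\HH^{n+1}$ contains infinitely many non-congruent, properly embedded, orientable critical minimal surfaces of genus $g$ with connected boundary. \smallskip

$(ii)$ For every $g\geq2$, the sphere $\Sp^4$ contains infinitely many M\"obius inequivalent, closed, embedded Willmore surfaces of genus $g$ that cross a round three-sphere orthogonally and are minimal for the hyperbolic metric on each side of it.
\end{corollary}

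\begin{remark}
Theorem \ref{Thm1} does not cover every pair $(g,b)$, and we do not treat non-orientable surfaces. We also make no claim about the nondegeneracy of $Y_N$.
\end{remark}

Criticality is a Neumann condition for a degenerate elliptic equation. Our second result converts it into a classical free boundary condition. Let
\[
\Sp^n_+=\{(r,y)\in\R\times\R^n: r^2+|y|^2=1,\ r\geq0\}.
\]
A \emph{free boundary minimal immersion} $\Sigma\to\Sp^n_+$ is a minimal immersion that meets the equator $\{r=0\}$ exactly along $\partial\Sigma$, and does so orthogonally. For a surface in the half-space, let $\bar h$ and $\bar H$ denote the Euclidean induced metric and mean curvature vector (the trace of the second fundamental form). The definitions of $\mathcal A$ and $U_3$ also apply to immersed surfaces.

\begin{theorem}\label{Thm2}
Let $\Sigma$ be a compact, connected, oriented surface with boundary. \smallskip

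\noindent $(i)$ Let $Z=(r,y):\Sigma\to\Sp^n_+$ be a free boundary minimal immersion. The closed form $*(y\,dr-r\,dy)$ may or may not be exact; suppose that
\begin{equation}\label{dual}
*(y\,dr-r\,dy)=dx,\qquad x:\Sigma\to\R^n .
\end{equation}
Then $X=(x,r)$ is a critical minimal immersion into $\HH^{n+1}$, smooth and immersed up to the boundary, and
\[
\mathcal A(X)=-\Area(Z).
\]

\noindent $(ii)$ Conversely, let $X=(x,r)$ be a critical minimal immersion, smooth and immersed up to the boundary. Suppose that $\partial\Sigma$ is connected and that $r^{-2}*dx$ is exact. Then $\gamma$ has constant curvature. After the dilation that makes this curvature $1$, $X$ arises as in $(i)$, and the metric induced by $Z$ is $\frac14|\bar H|^2\bar h$.
\end{theorem}

The local substitution (\ref{dual}) is a real form of the T-duality of string theory \cite{KT}, \cite{AlM}, \cite{RTW}; see \cite{De} for its application to surfaces with smooth boundary at infinity. What we add is that the condition $U_3=0$ forces the dual surface into a round hemisphere, with free boundary. Different correspondences, between minimal surfaces in $\HH^n$ and $\Sp^n$ and between harmonic maps to $\HH^3$ and de Sitter space, appear in \cite{WW} and \cite{HSW}.

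To prove Theorem \ref{Thm1} we build minimal surfaces in $\Sp^4_+$ from long chains of great spheres joined by small necks. The chains run between spheres that carry $p$ or $q$ necks. This follows the sphere-and-neck constructions of Kapouleas \cite{Ka} (see also \cite{Bu}), and we use the balancing principle of \cite{KKS} to remove the cokernel. We work with harmonic maps, because their necks are nearly linear. The symmetry group is chosen so that all periods in (\ref{dual}) vanish. The dual surface is a union of unit hemispheres joined by half-twisted bands. It lies at first in $\HH^5$, and an eigenvalue argument places it in a copy of $\HH^4$. When $p$ or $q$ is large, neighboring chains overlap in the limit, and it is their twisting that keeps them apart.

\subsection{Organization of the paper}
Theorem \ref{Thm2} is proved in Section \ref{SecDual}. In Section \ref{SecChain} we construct a single chain of spheres. In Section \ref{SecPer} we assemble the chains, close the periods, and lower the dimension to four. In Section \ref{SecEmb} we prove embeddedness and deduce Theorem \ref{Thm1} and Corollary \ref{Cor}.

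\section{Criticality and duality}\label{SecDual}

A map $X=(x,r)$ from a Riemann surface to $\HH^{n+1}$ is harmonic if and only if
\begin{equation}\label{harm}
d(r^{-2}*dx)=0,\qquad \Delta\log r=-r^{-2}|\nabla x|^2 .
\end{equation}
We will also use the identity
\begin{equation}\label{star}
\omega\cdot\omega+*\omega\cdot*\omega=|\omega|^2h,
\end{equation}
valid for a vector-valued one-form $\omega$ and any metric $h$ in the conformal class. Let $\hat\Sigma$ be the double of $\Sigma$.

\begin{lemma}\label{reflect}
Suppose a minimal immersion $X=(x,r)$ extends to a smooth immersion $\hat\Sigma\to\R^{n+1}$ with $x$ even and $r$ odd. Then $X$ is critical. So is its image under any isometry of $\HH^{n+1}$ that sends no point of $\gamma$ to infinity.
\end{lemma}

\begin{proof}
The extension meets $\{r=0\}$ orthogonally and is invariant under $r\mapsto-r$. The graph function in (\ref{graph}) is therefore even in $r$, and $U_3=0$. Isometries extend to M\"obius transformations commuting with $r\mapsto -r$, so they preserve the hypothesis.
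\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm2}]
$(i)$ We compute in the metric $h$ induced by $Z$, so that $\Delta Z=-2Z$. Put $\omega=y\,dr-r\,dy$. Then $*\omega$ is closed. Since $|y|^2=1-r^2$ and $y\cdot dy=-r\,dr$, we have $\omega\cdot\omega=dr^2+r^2h$. By (\ref{star}),
\begin{equation}\label{metric}
|\nabla x|^2=2r^2+|\nabla r|^2,\qquad dx\cdot dx+dr^2=(r^2+|\nabla r|^2)\,h .
\end{equation}
As $|\nabla r|=1$ on $\partial\Sigma$, the map $X$ is a conformal immersion up to the boundary. Furthermore,
\begin{equation}\label{back}
r^{-2}*dx=d(y/r),\qquad \Delta\log r=-2-r^{-2}|\nabla r|^2=-r^{-2}|\nabla x|^2 ,
\end{equation}
so (\ref{harm}) holds and $X$ is minimal. By Schwarz reflection, $Z$ extends smoothly to $\hat\Sigma$ with $r$ odd and $y$ even. Both $\omega$ and $*$ change sign under the reflection, so $x$ extends evenly. Lemma \ref{reflect} shows that $X$ is critical.

By (\ref{metric}) and (\ref{back}), the hyperbolic area of $\{r>\epsilon\}$ is
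\[
\int_{\{r>\epsilon\}}(-1-\Delta\log r)\,dA_h=-\Area_h\{r>\epsilon\}+\frac1\epsilon\int_{\{r=\epsilon\}}|\nabla r| .
\]
The last integral equals $2\int_{\{r>\epsilon\}}r\,dA_h$, which is a constant plus $O(\epsilon^2)$. Hence $\mathcal A(X)=-\Area(Z)$.

$(ii)$ Now we compute in $\bar h$. In the coordinates of (\ref{graph}), $\bar h_{ss}$ and $\bar h_{rr}$ are $1+O(r^2)$, and $\bar h_{rs}=O(r^3)$. Orient $\gamma$ so that $(s,r)$ is positive. Then
\[
r^{-2}*dx=-d(\gamma'/r)-3U_3\,ds+O(1)\,dr+O(r)\,ds ,
\]
with remainders smooth up to the boundary. Write $r^{-2}*dx=d\varphi$. Since $U_3=0$, the function $\varphi+\gamma'/r$ is smooth up to $\partial\Sigma$ and constant along it. We take this constant to be zero. Then $y=r\varphi$ is smooth and $y=-\gamma'+O(r^2)$. Consequently
\[
\lambda=r^{-2}-|\varphi|^2=r^{-2}(1-|y|^2)
\]
is smooth up to the boundary. Since $\operatorname{div}(r^2\nabla\varphi)=0$, equation (\ref{harm}) gives
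\[
\operatorname{div}(r^2\nabla\lambda)=-2\Delta\log r-2r^2|\nabla\varphi|^2=0 .
\]
Multiplying by $\lambda$ and integrating by parts, we see that $\lambda$ is constant. Thus $\varphi\cdot d\varphi=-r^{-3}dr$, and (\ref{star}) yields
\begin{equation}\label{etah}
dy\cdot dy+\lambda\,dr^2=r^2d\varphi\cdot d\varphi-r^{-2}dr^2=\eta\,\bar h,\qquad \eta=r^{-2}(1-|\nabla r|^2).
\end{equation}
By \cite[Lemma 3.1]{GNT}, $\eta=\frac14|\bar H|^2$. Evaluating (\ref{etah}) on $\partial_s$ and $\partial_r$ at the boundary gives $|\gamma''|^2=\eta=\lambda$ there. So $\gamma$ has constant curvature, and $\lambda>0$ because $\gamma$ is closed.

Dilate so that $\lambda=1$. Then $Z=(r,y)$ takes values in $\Sp^n_+$ and induces $\eta\bar h$. It is an immersion, since $\eta=0$ at a point would give both $dr=0$ and $|\nabla r|=1$ there. Equation (\ref{dual}) holds by construction. Differentiating it gives $r\Delta y=y\Delta r$, so $\Delta Z$ is parallel to $Z$ and $Z$ is minimal. Finally, $\partial_ry=0$ on $\partial\Sigma$, which is the free boundary condition.
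\end{proof}

\begin{remark}
For these surfaces $\frac14|\bar H|^2=(r^2+|\nabla r|_h^2)^{-1}\geq1$, with equality on $\partial\Sigma$. Thus $|\bar H|$ attains its maximum in the interior. This is the case that the smallness hypothesis of \cite{GNT} is used to exclude.
\end{remark}

\section{A chain of spheres}\label{SecChain}

Write points of $\R^5$ as $(r,u,v)$ with $u,v\in\mathbb C$. We also use the coordinates
\[
z=\re u+i\re v,\qquad w=\im u+i\im v .
\]
Define isometries by
\begin{gather*}
\sigma_1(r,u,v)=(r,u,-v),\qquad \sigma_2(r,u,v)=(-r,u,v),\\
\sR(\alpha,\beta)(r,u,v)=(r,e^{i\alpha}u,e^{i\beta}v),\qquad \ba_m(r,z,w)=(r,e^{2\pi i/m}z,w).
\end{gather*}
The rotations $\sR(\alpha,\beta)$ commute with $\sigma_1$ and $\sigma_2$. For a map $Z$ into $\Sp^4$, let $\tau(Z)=\Delta Z+|\nabla Z|^2Z$ be its tension field.

\subsection{Beads}
Let $\iota=(r^\circ,u^\circ,v^\circ)$ be the inclusion of $\Sp^2=\Sp^4\cap\{w=0\}$ in $\Sp^4$. A \emph{bead} is a copy of $\Sp^2$ with an integer $m$, a symmetry group $G$, and a conformal coordinate $\zeta=s+i\theta$, $\theta\in\R/2\pi\mathbb Z$. There are three kinds.
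\begin{itemize}
\item A \emph{middle} bead has $m=2$, $G=\langle\sigma_1,\sigma_2\rangle$, and $z/(1+r)=\tanh(\zeta/2)$ for $s\in\R$. Thus $\iota=(\sech s\cos\theta,\ \tanh s,\ \sech s\sin\theta)$.
\item An \emph{initial} bead has $m\geq2$, $G=\langle\sigma_1,\sigma_2,\ba_m\rangle$, and $z/(1+r)=\tanh(\zeta/2)^{2/m}$ for $s\geq0$. This parametrizes the sector $|\arg z|\leq\pi/m$, and the circle $s=0$ is mapped to its two edges.
\item A \emph{final} bead is obtained from an initial bead by $(s,u)\mapsto(-s,-u)$.
\end{itemize}
We call $\{|s|\leq1\}$ the \emph{core}, and the points $z=\pm1$, where $s=\pm\infty$, the \emph{tips}. In each case $\sigma_1$ and $\sigma_2$ act by $\theta\mapsto-\theta$ and $\theta\mapsto\pi-\theta$.

We write $O_1(h)$ for a function which, together with its gradient in the flat metric $|d\zeta|^2$, is bounded by $Ch$. Let $\rho=e^{-|s|}$. Outside the core the round metric is comparable to $\rho^2|d\zeta|^2$, and
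\begin{equation}\label{model}
r^\circ+iv^\circ=\tfrac4m\,\rho\,e^{i\theta}+O_1(\rho^3),\qquad u^\circ=\pm1+O_1(\rho^2).
\end{equation}

Let $P$ be the pointwise orthogonal projection onto $\iota^\perp$. On a middle bead let
\[
\mathcal K=\operatorname{span}\{\partial_s\iota,\ (0,iu^\circ,0),\ (0,0,iv^\circ)\},
\]
and on the other beads let $\mathcal K=\{0\}$.

\begin{lemma}\label{bead}
Use the round metric on a bead. For each $G$-equivariant section $f$ of $\iota^\perp$ with $\|f\|_{L^\infty}$ small, there are a $G$-equivariant map $Z_f\in W^{2,4}(\Sp^2,\Sp^4)$ and an element $k\in\mathcal K$ with
\[
P\tau(Z_f)=f+1_{\rm core}\,k,\qquad \|Z_f-\iota\|_{C^{1,1/2}}+\|\tau(Z_f)\|_{L^\infty}\leq C\|f\|_{L^\infty}.
\]
If small sections $f_i$ converge weak-$*$ to $f$, then $Z_{f_i}\to Z_f$ in $C^1$ and $\tau(Z_{f_i})\to\tau(Z_f)$ weak-$*$.
\end{lemma}

\begin{proof}
Write $Z=(\iota+V)/|\iota+V|$, where $V$ is an equivariant section of $\iota^\perp$. The linearization of $P\tau(Z)$ at $V=0$ is the self-adjoint Jacobi operator of $\iota$. Its tangential kernel consists of the conformal vector fields. On normal fields it is $\Delta+2$, with kernel spanned by linear functions times constant normal vectors. The elements of the kernel invariant under $\sigma_1$ and $\sigma_2$ are the combinations of the three fields displayed above. No nonzero combination is invariant under $\ba_m$. Hence the equivariant kernel is $\mathcal K$, and $1_{\rm core}\mathcal K$ is a complement to the range.

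It follows that $(V,k)\mapsto P\tau(Z)-1_{\rm core}k$ is a local diffeomorphism from $(W^{2,4}\cap\mathcal K^\perp)\times\mathcal K$ to $L^4$, where all sections are equivariant. The estimate follows from $W^{2,4}\subset C^{1,1/2}$ and $|\tau(Z)|\leq2|P\tau(Z)|$. The last assertion follows from the compactness of $W^{2,4}\subset C^1$ and local uniqueness.
\end{proof}

Write $Z_f=(r,u,v)$. At a tip, symmetry forces $r=v=0$ and $du=0$. The value of $u$ there is $u^\pm=\pm e^{i\omega^\pm}$, with $|\omega^\pm|\leq C\|f\|_{L^\infty}$. If $\|f\|_{L^\infty}\leq\kappa$, the $C^{1,1/2}$ bound gives, outside the core,
\begin{equation}\label{tip}
r=r^\circ+O_1(\kappa\rho),\qquad v=v^\circ+O_1(\kappa\rho),\qquad u=u^\pm+O_1(\rho^2+\kappa\rho^{3/2}).
\end{equation}

\subsection{The glued map}
Fix $p,q\geq2$ and $\Theta\in\{\pi/2,\pi\}$. For a large integer $N$, define $L>1$ and $a,\kappa,\delta$ by
\begin{equation}\label{scales}
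a=4e^{-L},\qquad 2NLa=\Theta,\qquad \kappa=a\sqrt L,\qquad \delta=L^{-1/4}.
\end{equation}
Note that
\[
a=o(\kappa),\qquad \kappa=o(aL),\qquad \kappa\leq C\sqrt a,\qquad N\kappa=O(\delta^2).
\]
All estimates below are uniform in $N$, in the index $j$, and in the parameters.

Take beads numbered $0,\dots,N$. Bead $0$ is initial with $m_0=p$, bead $N$ is final with $m_N=q$, and the others are middle beads with $m_j=2$. Let $\mathcal B$ be the set of pairs $(\xi,f)$, where
\[
\xi=(\lambda_j,\mu_j,\nu_j)_{j=1}^N\in[-\delta,\delta]^{3N},\qquad f=(f_j)_{j=0}^N,
\]
and $f_j$ is an equivariant section of $\iota^\perp$ on bead $j$ with $\|f_j\|_{L^\infty}\leq\kappa$. With the weak-$*$ topology on the $f_j$, the set $\mathcal B$ is compact, convex and metrizable.

Given $(\xi,f)\in\mathcal B$, the twisting rate, size and bending angle of the $j$-th neck are
\[
a_j=a(1+\lambda_j),\qquad \epsilon_j=a(1+\mu_j),\qquad d_j=\frac{\pi}{2N}(1+\nu_j).
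\]
Set $\beta_j=d_1+\dots+d_j$ and $\beta_0=0$. Define $0=t_0<\dots<t_N$ by
\[
e^{-(t_j-t_{j-1})}=\tfrac1{64}\,m_{j-1}m_j\,\epsilon_j^2 ,
\]
so that $t_j-t_{j-1}=2L+O(1)$.

We work on the cylinder $M=[0,t_N]\times S^1$, which we map to bead $j$ by $s=t-t_j$. The circles at the midpoints $\bar t_j=\frac12(t_{j-1}+t_j)$ cut $M$ into pieces $D_0,\dots,D_N$, with $\{t=t_j\}\subset D_j$. Let $1_{D_j}$ be the indicator of the $G$-orbit of $D_j$ in bead $j$, and put
\[
Z_j=(r_j,u_j,v_j)=Z_{1_{D_j}f_j}.
\]
This map is harmonic off that orbit.

Fix a smooth function $\psi$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Let $\psi_j(t)=\psi(t-t_{j-1})\psi(t_{j+1}-t)$, omitting the undefined factor when $j=0$ or $j=N$. Let $\hat u_j=\psi_ju_j+(1-\psi_j)u_j^\pm$, where the sign is that of $t-t_j$. Define $\phi(t)$ by
\[
\phi(0)=0,\qquad \phi'(t)=\sum_{j=1}^Na_j\,\psi(t-t_{j-1})\,\psi(t_j-t).
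\]
The glued map is $Z=W/|W|$, where
\begin{equation}\label{ansatz}
W=\Big(\sum_{j=0}^N\psi_jr_j,\quad e^{i\phi}\,\hat u_0\prod_{j=1}^N\frac{\hat u_j}{u_j^-},\quad \sum_{j=0}^Ne^{i\beta_j}\psi_jv_j\Big).
\end{equation}
It is equivariant under $\sigma_1$ and $\sigma_2$.

On $D_j$ we use the moving frame
\[
\sR=\sR(\alpha_j(t),\beta_j),\qquad \alpha_j(t)=\phi(t)+j\pi+\sum_{l=1}^j(\omega_{l-1}^+-\omega_l^-).
\]
In this frame
\[
\sR^{-1}W=(r_j+r',\ u_j(1+u'),\ v_j+v').
\]
Here, for $t\geq t_j$,
\[
r'=\psi_{j+1}r_{j+1},\qquad u'=\psi_{j+1}\Big(\frac{u_{j+1}}{u_{j+1}^-}-1\Big),\qquad v'=e^{id_{j+1}}\psi_{j+1}v_{j+1},
\]
and for $t\leq t_j$ there are corresponding formulas with bead $j-1$. On the core, $\sR$ is constant and $Z=\sR Z_j$.

On the rest of $D_j$ let $\rho=e^{-|t-t_j|}$, and let $\rho'=e^{-|t-t_{j\pm1}|}$ refer to the nearer neighbor. Then
\[
\rho\rho'\leq Ca^2,\qquad \rho'\leq Ca\leq C^2\rho .
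\]
Since $\kappa\leq C\sqrt a$, the estimates (\ref{model}) and (\ref{tip}) give
\begin{equation}\label{tails}
r_j,v_j=O_1(\rho),\quad u_j-u_j^\pm=O_1(\rho^2),\quad r',v'=O_1(\rho'),\quad u'=O_1(a\rho').
\end{equation}
Hence $|W|=1+O_1(a^2)$, and
\begin{equation}\label{onbead}
\sR^{-1}Z=\iota+O(\kappa),\qquad \sR^{-1}dZ=d\iota+O(\kappa\rho+a).
\end{equation}

We also record the form of $Z=(r,u,v)$ on the $j$-th neck, $t_{j-1}+2\leq t\leq t_j-2$. Put
\[
\varrho_-=\frac{4}{m_{j-1}}e^{t_{j-1}-t},\qquad \varrho_+=\frac4{m_j}e^{t-t_j},\qquad \varrho=\varrho_-+\varrho_+ ,
\]
so that $4\varrho_-\varrho_+=\epsilon_j^2$. Then
\begin{equation}\label{neck}
\begin{aligned}
r&=\varrho\cos\theta+O_1(\kappa\varrho+\varrho^3),\\
u&=e^{i(a_jt+\mathrm{const})}\big(1+O_1(\varrho^2)\big),\\
e^{-i\beta_{j-1}}v&=(\varrho_-+e^{id_j}\varrho_+)\sin\theta+O_1(\kappa\varrho+\varrho^3).
\end{aligned}
\end{equation}

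\begin{lemma}\label{error}
Compute tension fields in the round metric of bead $j$. Then $\sR^{-1}\tau(Z)-\tau(Z_j)$ vanishes on the core and is $O(a)$ on $D_j$.
\end{lemma}

\begin{proof}
The first claim is clear. Outside the core we use the flat metric, in which we must show that the difference is $O(a\rho^2)$. If $\top$ denotes projection orthogonal to $W$, then
\[
\tau(Z)=|W|^{-1}\big(\Delta W-2\nabla\log|W|\cdot\nabla W\big)^\top .
\]
The second term is $O(a^2\rho)$, which is $O(a\rho^2)$.

Let $\tilde u=u_j(1+u')$. We have $|\Delta Z_j|\leq C\rho^2$ and $|\phi'|+|\phi''|\leq Ca$, and $\phi''$ is supported where $|s|\leq2$. Using (\ref{tails}), we find
\[
\sR^{-1}\Delta W=\Delta Z_j+(\Delta r',\,u_j\Delta u',\,\Delta v')-(\phi')^2(0,\tilde u,0)+O(a\rho^2).
\]
Where $|s|\leq2$, the two middle terms are $O(a^2)$. Where $|s|\geq2$, the neighboring bead is harmonic and is not cut off, so
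\[
(\Delta r',\,u_j\Delta u',\,\Delta v')=-|\nabla Z_{j\pm1}|^2\,(r',\tilde u,v').
\]
Both middle terms are then $O(a^2)$ times a vector of the form $\sR^{-1}W+O(\rho)$, so their projections are $O(a^2\rho)$. Finally, $\sR^{-1}W=Z_j+O(a)$, so the projection of $\Delta Z_j$ is $\tau(Z_j)+O(a\rho^2)$.
\end{proof}

\subsection{Balancing}
Let $F^1(t)$, $F^2(t)$ and $F^3(t)$ be the averages over $\{t\}\times S^1$ of
\[
\im(\bar u\,\partial_tu),\qquad |\partial_tZ|^2-|\partial_\theta Z|^2,\qquad \im(\bar v\,\partial_tv).
\]
Their $t$-derivatives are the averages of the inner product of the flat tension field with
\begin{equation}\label{fields}
(0,iu,0),\qquad 2\partial_tZ,\qquad (0,0,iv),
\end{equation}
respectively. Write $F^l_j=F^l(\bar t_j)$. At $\bar t_j$ we have $\varrho=O(a)$, so (\ref{neck}) gives
\begin{equation}\label{flux}
\begin{aligned}
F^1_j&=a_j+O(a^2),\\
F^2_j&=a_j^2-\tfrac12\epsilon_j^2(1+\cos d_j)+O(a^2\kappa),\\
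F^3_j&=\tfrac14\epsilon_j^2\sin d_j+O(a^2\kappa).
\end{aligned}
\end{equation}

\begin{proposition}\label{chain}
For $N$ large there is $(\xi,f)\in\mathcal B$ for which $Z$ is harmonic and weakly conformal, and
\[
\alpha_N(t_N)=N\pi+\Theta,\qquad \beta_N=\pi/2 .
\]
\end{proposition}

\begin{proof}
Denote averages over $1\leq j\leq N$ by brackets $[\,\cdot\,]$. By (\ref{scales}), the total twist $T=\alpha_N(t_N)-N\pi$ satisfies
\[
T=\sum_ja_j\big(2L+O(1)\big)+O(N\kappa)=\Theta(1+[\lambda])+O(\delta^2).
\]
Define $\mathcal G=(\mathcal G^1_j,\mathcal G^2_j,\mathcal G^3_j)_{j=1}^N$ by the first equalities below. The second equalities follow from (\ref{flux}) and $N\kappa=O(\delta^2)$:
\begin{align*}
\mathcal G^1_j&=a^{-1}(F^1_j-[F^1])+T/\Theta-1&&=\lambda_j+O(\delta^2),\\
\mathcal G^2_j&=\tfrac12a^{-2}F^2_j&&=\lambda_j-\mu_j+O(\delta^2),\\
\mathcal G^3_j&=\tfrac{8N}{\pi}a^{-2}(F^3_j-[F^3])+[\nu]&&=\nu_j+2(\mu_j-[\mu])+O(\delta^2).
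\end{align*}
Thus $\mathcal G=\Lambda\xi+O(\delta^2)$, where $\Lambda$ is linear and $\Lambda^{-1}$ is bounded in the supremum norm independently of $N$.

Let $E_j$ be the equivariant section on bead $j$ that equals $P(\sR^{-1}\tau(Z)-\tau(Z_j))$ on $D_j$ and vanishes off the orbit of $D_j$. Consider the map
\[
(\xi,f)\longmapsto\big(\xi-\Lambda^{-1}\mathcal G,\ -E\big).
\]
It sends $\mathcal B$ to itself for large $N$, because $C\delta^2\leq\delta$ and, by Lemma \ref{error}, $|E_j|\leq Ca\leq\kappa$.

This map is continuous. Indeed, $1_{D_j}f_j$ is weak-$*$ continuous in $(\xi,f)$, so each $Z_j$ varies continuously in $C^1$. This gives the continuity of $\mathcal G$. On $D_j$ the neighboring beads are harmonic, so $E_j$ is an affine function of $\tau(Z_j)$ whose coefficients depend continuously on $\xi$ and on the first jets of $Z_j$ and $Z_{j\pm1}$. Hence $E_j$ is weak-$*$ continuous. By the Schauder-Tychonoff theorem there is a fixed point.

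At the fixed point $\mathcal G=0$. Averaging over $j$ gives $T=\Theta$ and $[\nu]=0$, so $\beta_N=\pi/2$. It follows that $F^1_j$ and $F^3_j$ do not depend on $j$, and $F^2_j=0$. Since $f_j=-E_j$,
\[
P\sR^{-1}\tau(Z)=1_{\rm core}\,k_j\quad\text{on }D_j,\qquad k_j\in\mathcal K .
\]
By (\ref{onbead}), $P$ is injective on $(\sR^{-1}Z)^\perp$. So $\tau(Z)$ vanishes except possibly on the cores of the middle beads, where $\sR^{-1}\tau(Z)=k_j+O(\kappa|k_j|)$. Because $F^l_j=F^l_{j+1}$, the tension field is $L^2$-orthogonal on this core to the three fields (\ref{fields}). After applying $\sR^{-1}$, these are $O(\kappa)$-close to a fixed basis of $\mathcal K$. Hence $k_j=0$, and $Z$ is harmonic and smooth. The maps $Z_0$ and $Z_N$ are harmonic on the full orbits of their cores, since $f_0$ and $f_N$ vanish there.

It remains to show that the Hopf differential $\Phi\,d\zeta^2$ of $Z$ vanishes. Near $t=0$ it comes from an $\ba_p$-invariant holomorphic quadratic differential on bead $0$. It therefore descends to the quotient by $\ba_p$, which has coordinate $\tanh^2(\zeta/2)$, with at most simple poles at the two cone points. The same holds at $t=t_N$. So $\Phi\,d\zeta^2$ is defined on the Riemann sphere obtained from $M$ by identifying $\theta$ with $-\theta$ on both boundary circles. On this sphere $d\zeta^2$ has simple poles at the four cone points and no zeros. Hence $\Phi$ is constant. It is real by $\sigma_1$-symmetry, and its real part is a multiple of $F^2_j=0$.
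\end{proof}

\section{The period problem}\label{SecPer}

From now on $Z$ is the map of Proposition \ref{chain}, and $N$ is large.

\begin{lemma}\label{signs}
The map $Z$ is an immersion; near $t=0$ and $t=t_N$ this is understood on the end beads. Moreover, $r>0$ for $|\theta|<\pi/2$, and $\re v+\im v>0$ for $0<\theta<\pi$.
\end{lemma}

\begin{proof}
By symmetry, $r$ vanishes where $\cos\theta=0$ and $v$ vanishes where $\sin\theta=0$. Also $0\leq\beta_j\leq\pi/2$, so $\cos\beta_j+\sin\beta_j\geq1$.

Fix a large number $S$. At distance at least $S$ from every $t_j$, the errors for $r$ and $v$ in (\ref{neck}) are small multiples of $\varrho$ in $C^1$. This gives the signs there, and shows that the conformal map $Z$ has $\partial_\theta Z\neq0$. On $\{|t-t_j|\leq S\}$, the map $Z$ is $C^1$-close to a rotation of $\iota$. The two functions are $C^1$-close to $r^\circ$ and $(\cos\beta_j+\sin\beta_j)v^\circ$, and vanish on the same great circles as these. The claims follow there too.
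\end{proof}

Let $\ba=\ba_p$ and $\bb=\sR_N\ba_q^{-1}\sR_N^{-1}$, where $\sR_N=\sR(N\pi+\Theta,\pi/2)$. The equivariance of the end beads says that
\begin{equation}\label{ends}
Z(0,\theta)=\ba Z(0,-\theta),\qquad Z(t_N,\theta)=\bb Z(t_N,-\theta),\qquad 0\leq\theta\leq\pi .
\end{equation}
The map $\bb$ rotates the plane $\{u\in e^{i\Theta}\R,\ v\in i\R\}$ and fixes its orthogonal complement. Let $\Gamma=\langle\ba,\bb\rangle$. We use two cases.

\smallskip
\noindent\emph{Case I: $\Theta=\pi/2$.} Then $\bb(z,w)=(z,e^{\pm2\pi i/q}w)$ and $\Gamma\cong\mathbb Z_p\times\mathbb Z_q$.

\smallskip
\noindent\emph{Case II: $\Theta=\pi$ and $q=2$.} Then $\bb(z,w)=(-\bar z,\bar w)$ and $\Gamma$ is dihedral of order $2p$.
\smallskip

Let $\Omega=[0,t_N]\times[-\frac\pi2,\frac\pi2]$. Form $\Sigma$ from $\Gamma\times\Omega$ by the identifications
\[
(\bg,0,\theta)\sim(\bg\ba,0,-\theta),\qquad (\bg,t_N,\theta)\sim(\bg\bb,t_N,-\theta),\qquad 0\leq\theta\leq\pi/2 .
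\]
At each end, $p$ or $q$ sectors fit together to form a disk in an end bead. So $\Sigma$ is a compact connected Riemann surface with boundary, on which $\Gamma$ acts holomorphically.

The surface $\Sigma$ retracts to a graph with $|\Gamma|$ edges and $|\Gamma|/p+|\Gamma|/q$ vertices. Its boundary components correspond to the cosets of $\langle\ba\bb^{-1}\rangle$. Therefore
\begin{equation}\label{top}
\begin{aligned}
&\text{Case I:}&&\chi(\Sigma)=p+q-pq,&&b=\gcd(p,q);\\
&\text{Case II:}&&\chi(\Sigma)=2-p,&&b=p .
\end{aligned}
\end{equation}
By (\ref{ends}), Lemma \ref{signs} and $\sigma_2$-symmetry, $Z$ extends to a $\Gamma$-equivariant free boundary minimal immersion $Z=(r,y):\Sigma\to\Sp^4_+$, where $y=(u,v)$.

\begin{lemma}\label{periods}
Equation (\ref{dual}) has a $\Gamma$-equivariant solution $x=(x^u,x^v):\Sigma\to\mathbb C^2$. On $\Omega$, the component $x^u$ is odd in $\theta$ and $x^v$ is even.
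\end{lemma}

\begin{proof}
Solve (\ref{dual}) on the rectangle $\Omega$, with the normalization
\begin{equation}\label{norm}
x^u(0,0)=0,\qquad \re x^v(0,0)=0,\qquad \im x^v(t_N,0)=0 .
\end{equation}
The reflection $\theta\mapsto-\theta$ changes the signs of $*$ and $v$, which gives the stated parities. In particular $x^u=0$ on $\{\theta=0\}$. Hence $x(0,0)$ is fixed by $\ba$, and $x(t_N,0)$ is fixed by $\bb$.

Continue $x$ as a solution of (\ref{dual}) to the disk formed by the $p$ sectors around $(0,0)$. The functions $x\circ\ba$ and $\ba x$ have the same differential and agree at the center, so they are equal. The same argument applies to $\bb$ at the other end. Thus the equivariant extension of $x|_\Omega$ is well defined on $\Sigma$ and solves (\ref{dual}).
\end{proof}

By Theorem \ref{Thm2}, $X=(x,r)$ is a critical minimal immersion into $\HH^5$.

\begin{proposition}\label{four}
The function $|x|^2+r^2$ is constant. Hence $X$ takes values in a totally geodesic copy of $\HH^4$.
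\end{proposition}

\begin{proof}
Let $\Psi=x\cdot y$. By (\ref{dual}) we have $y\cdot dx=*dr$. Together with (\ref{back}), this gives
\begin{equation}\label{Psi}
r\,d\Psi-\Psi\,dr=r^2d(\Psi/r)=\tfrac12*d(|x|^2+r^2).
\end{equation}
Applying $d*$ gives $r\Delta\Psi=\Psi\Delta r$. So $\Delta\Psi+2\Psi=0$ in the metric induced by $Z$.

The function $\Psi$ extends smoothly and evenly to $\hat\Sigma$. It is $\Gamma$-invariant, and by Lemma \ref{periods} it is odd in $\theta$. It therefore vanishes on all four sides of the quadrilateral
\[
Q=[0,t_N]\times[0,\pi]\subset\hat\Sigma ,
\]
whose angles are $\pi/p$ and $\pi/q$.

The function $\ell=\re v+\im v$ solves the same equation. By Lemma \ref{signs} it is nonnegative on $Q$ and positive for $0<\theta<\pi$, including on the sides $t=0$ and $t=t_N$. Let $\varphi_1>0$ be the first Dirichlet eigenfunction of $Q$, with eigenvalue $\lambda_1$. Green's formula and the Hopf lemma give
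\[
(\lambda_1-2)\int_Q\varphi_1\ell=-\int_{\partial Q}\ell\,\partial_\nu\varphi_1>0 .
\]
Thus $\lambda_1>2$, so $\Psi=0$ on $Q$, and by symmetry on $\Sigma$. The proposition follows from (\ref{Psi}).
\end{proof}

\section{Embeddedness}\label{SecEmb}

We first describe $X$ on the scale of a bead. Use the orientation $*dt=d\theta$. For $\iota$, equation (\ref{dual}) is solved by $x^\circ=(-v^\circ,u^\circ)$, which is a rotation of the $z$-plane through a right angle. So the dual of $\iota$ is a unit hemisphere.

Let $o_j=x(t_j,0)$ and $\sR_j=\sR(\alpha_j(t_j),\beta_j)$. Integrating (\ref{dual}) and using (\ref{onbead}), we obtain
\begin{equation}\label{Xbead}
x=o_j+\sR_jx^\circ+O(aL),\qquad r=r^\circ+O(\kappa)\qquad\text{on }D_j\cap\Omega .
\end{equation}
Where $|s|$ is bounded, both errors are $O(\kappa)$ in $C^1$ on the bead.

We have $o_j=(0,o_j^v)$. Comparing (\ref{Xbead}) for consecutive beads at $(\bar t_j,0)$ gives $o_j^v-o_{j-1}^v=2e^{i\beta_j}+o(1)$. In the coordinates $(z,w)$, write $o_j=(iz_j,-iw_j)$ with $z_j$ and $w_j$ real. By (\ref{norm}), $z_0=w_N=0$, and
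\begin{equation}\label{centers}
\begin{gathered}
z_j-z_{j-1}=2\cos\beta_j+o(1),\qquad w_{j-1}-w_j=2\sin\beta_j+o(1),\\
\beta_j=\frac{\pi j}{2N}+o(1),\qquad (z_j,w_j)=\frac{4N}\pi(\sin\beta_j,\cos\beta_j)+o(N).
\end{gathered}
\end{equation}

The next lemma treats the necks, where two consecutive hemispheres are nearly tangent.

\begin{lemma}\label{neckinj}
For a sequence $N\to\infty$, let $\mathbf p,\mathbf p'\in\Omega$ be points of the same neck at which $\varrho\to0$. If $X(\mathbf p)=X(\mathbf p')$, then $\mathbf p=\mathbf p'$ for large $N$.
\end{lemma}

\begin{proof}
Let $j$ be the index of the neck, and let $t,t'$ be the first coordinates of the two points. As $\varrho$ is convex, $\varrho\to0$ uniformly between them. Rotate $v$ by $e^{-i\beta_{j-1}}$. Then (\ref{neck}) gives
\begin{equation}\label{mono}
dx^v=*(v\,dr-r\,dv)=\varrho^2\,dt+o(\varrho^2).
\end{equation}
Integrate from $\mathbf p$ to $\mathbf p'$, first in $\theta$ and then in $t$. We get $\int_t^{t'}\varrho^2=o(\varrho(t)^2)$. Since $|\partial_t\varrho|\leq\varrho$, it follows that $t'-t\to0$.

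Let $\varrho_0=\varrho(t)$, and let $\sigma$ be the cylinder coordinate centered at $t$. We have $\varrho^2-(\partial_t\varrho)^2=\epsilon_j^2$ and $a_j/\epsilon_j\to1$. So, along a subsequence,
\[
\varrho/\varrho_0\to e(\sigma)=\cosh\sigma+c_1\sinh\sigma,\qquad a_j/\varrho_0\to c_2,\qquad c_1^2+c_2^2=1 .
\]
After a constant rotation of $u$, (\ref{neck}) gives $\re u\to1$, $\im u/\varrho_0\to c_2\sigma$ and $r/\varrho_0\to e\cos\theta$, in $C^1$ on $\{|\sigma|\leq1\}$. From (\ref{dual}) and (\ref{mono}) we conclude that
\[
\Big(\frac r{\varrho_0},\ \frac{\re x^u}{\varrho_0},\ \frac{\im x^u}{\varrho_0^2},\ \frac{\re (x^v-x^v(t,0))}{\varrho_0^2}\Big)
\]
converges in $C^1$ to
\[
\Big(e\cos\theta,\ e'\sin\theta,\ c_2(\sigma e'-e)\sin\theta,\ \int_0^\sigma e^2\Big).
\]
On $\{\sigma=0\}$ this is the unit semicircle $(\cos\theta,\,c_1\sin\theta,\,-c_2\sin\theta,\,0)$, and there the last component has $\sigma$-derivative $1$. The limit is therefore an embedding near $\{\sigma=0\}$. The same is true of the approximating maps, on a fixed neighborhood, which proves the lemma.
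\end{proof}

\begin{proposition}\label{emb}
For $N$ large, $X$ is injective on the compact surface $\Sigma$.
\end{proposition}

\begin{proof}
Suppose not. By equivariance, along a sequence $N\to\infty$ there are $\mathbf p\in D_j\cap\Omega$, $\mathbf p'\in D_{j'}\cap\Omega$ and a fixed $\bg\in\Gamma$ such that
\[
\mathbf p\neq\bg\mathbf p'\ \text{ in }\Sigma,\qquad X(\mathbf p)=\bg X(\mathbf p').
\]
We pass to subsequences freely. By (\ref{Xbead}), $|o_j-\bg o_{j'}|\leq2+o(1)$.

The group $\Gamma$ preserves $|z|$ and $|w|$, so (\ref{centers}) gives $j-j'=o(N)$. If $j\leq N/2$, the numbers $z_l$ are nonnegative and increase by at least $\sqrt2-o(1)$ at each step, up to the indices in question. Hence $|j-j'|\leq1$. If $j\geq N/2$, the numbers $w_l$ give the same conclusion.

It follows that $|o_j-\bg o_j|$ is bounded. If $j\to\infty$, then $z_j\to\infty$, so $\bg$ fixes $(z,w)=(i,0)$. In both Cases I and II this means $\bg\in\langle\bb\rangle$. If $N-j\to\infty$, then similarly $\bg$ fixes $(0,i)$ and $\bg\in\langle\ba\rangle$. Since $\langle\ba\rangle\cap\langle\bb\rangle$ is trivial, three cases remain.

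\smallskip
\noindent\emph{Case 1: $\bg=1$.} Translate by $-o_j$ and rotate by $\sR_j^{-1}$. By (\ref{Xbead}), the images of $D_j\cap\Omega$ and $D_{j'}\cap\Omega$ converge to subsets of a single unit hemisphere, or of two unit hemispheres that touch only at a tip. If the limit of $X(\mathbf p)$ is not a tip, then $j=j'$ and both points have bounded $s$. This contradicts the $C^1$ convergence of $X$ to an embedding. If the limit is a tip, then both points lie in the corresponding neck with $\varrho\to0$, which contradicts Lemma \ref{neckinj}.

\smallskip
\noindent\emph{Case 2: $\bg=\ba^k\neq1$ and $j,j'$ are constant.} Translate by $-o_0$, which commutes with $\ba$. For fixed $l\geq1$, the image of $D_l\cap\Omega$ converges to the unit hemisphere in $\{w=0\}$ centered at $z=2li$. The image of $D_0\cap\Omega$ converges to the sector $|\arg(z/i)|\leq\pi/p$ of the unit hemisphere centered at $0$.

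If $j\neq j'$, the two limit sets are disjoint. Indeed, when both indices are positive the centers are more than $2$ apart. When one index is $0$, the hemispheres touch only at a point outside the relevant sector.

If $j=j'=0$, the limit point lies on the common boundary of two sectors, away from the tips. There $X$ converges in $C^1$ to an embedding, a contradiction.

Finally, let $j=j'\geq1$. The two limit hemispheres can intersect when $p\geq6$. Let $z$ and $z'$ be the limits of the $z$-coordinates of $x(\mathbf p)$ and $x(\mathbf p')$, so that $z=e^{2\pi ik/p}z'\neq0$. The point $z$ is equidistant from the two centers, so $z'=-\bar z$. Since $z'\neq z$,
\begin{equation}\label{opp}
\re z'=-\re z\neq0 .
\end{equation}
In particular neither limit is a tip, and both points have bounded $s$. There (\ref{Xbead}) gives
\[
x^u=-e^{i\alpha_j(t_j)}v^\circ+O(\kappa),\qquad \alpha_j(t_j)=j\pi+2jaL\,(1+o(1)).
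\]
As $v^\circ$ is real and $\kappa=o(aL)$, we obtain
\[
\frac{\im x^u(\mathbf p)}{2jaL}\to\re z,\qquad \frac{\im x^u(\mathbf p')}{2jaL}\to\re z' .
\]
But $\im x^u$ is the real part of the $w$-coordinate of $x$, which $\ba$ preserves. The two left sides are therefore equal, contradicting (\ref{opp}).

\smallskip
\noindent\emph{Case 3: $\bg\in\langle\bb\rangle$, $\bg\neq1$, and $N-j$, $N-j'$ are constant.} Translate by $-o_N$ and rotate by $\sR_N^{-1}$. This turns $\bb$ into $\ba_q^{-1}$. Since
\[
\alpha_j(t_j)-\alpha_N(t_N)=-(N-j)\big(\pi+2aL(1+o(1))\big),
\]
the argument of Case 2 applies, with the beads counted from the other end.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm1}]
Hypothesis $(i)$ is the special case $q=2$, $p=2-\chi(\Sigma)$ of $(iii)$. By (\ref{top}), Case I realizes $(iii)$, and Case II with $p=b$ realizes $(ii)$.

By Propositions \ref{four} and \ref{emb}, $X$ embeds $\Sigma$ in the closure of a totally geodesic $\HH^4\subset\HH^5$. Choose an ideal point of this $\HH^4$ that is not on $X(\partial\Sigma)$, and send it to infinity by an isometry. The image $Y_N$ is a properly embedded minimal surface in the half-space $\HH^4$, smooth up to the boundary. It is critical by Lemma \ref{reflect}.

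By (\ref{AMf}), the isometry does not change the renormalized area. So $\mathcal A(Y_N)=-\Area(Z)$ by Theorem \ref{Thm2}. By (\ref{onbead}), the area of $Z$ on $D_j\cap\Omega$ is $2\pi+O(\kappa)$ for a middle bead, and $2\pi/m_j+O(\kappa)$ for an end bead. Since $N\kappa\to0$,
\[
\Area(Z)=2\pi|\Gamma|\Big(N-1+\frac1p+\frac1q\Big)+o(1)=2\pi\big(\chi(\Sigma)+|\Gamma|N\big)+o(1).
\]
This is (\ref{areaN}), with $k=|\Gamma|$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
The condition $U_3=0$ is preserved by the standard inclusion $\HH^4\subset\HH^{n+1}$. The surfaces $Y_N$ have distinct renormalized areas for large $N$, and $(i)$ follows.

For $(ii)$, take $\Sigma$ with $b\leq2$ and $\chi(\Sigma)=1-g$. The union of $\bar Y_N$ and its reflection in $\{r=0\}$ is a smooth, closed, embedded surface of genus $g$. It is hyperbolically minimal off $\{r=0\}$, so it satisfies the conformally invariant Willmore equation there, and by continuity everywhere. The integral of the squared norm of its trace-free second fundamental form is a M\"obius invariant. By (\ref{AMf}) and (\ref{areaN}), this integral equals $8\pi kN+o(1)$, so it distinguishes the surfaces for large $N$.
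\end{proof}

\end{document}
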